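\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\osc}{osc}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}

\title{Finitely many default cascades in large portfolios with stochastic volatility and common noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a structural model for a large credit portfolio in which each asset has its own stochastic volatility, all assets are exposed to a systemic Brownian motion, and every default lowers the value of the survivors. The limiting loss process can jump, each jump being a macroscopic default cascade. We prove that almost surely, for every strength of contagion, cascades do not accumulate at any positive time, and that there are finitely many if the initial density is subcritical near the barrier. The Dirichlet condition holds pointwise outside a discrete set of times, and at those times the density at the barrier equals its critical value exactly. For constant volatility and no systemic noise, non-accumulation was conjectured by Delarue, Nadtochiy and Shkolnikov and proved by Munoz, who counted oscillations of a solution to the heat equation. With stochastic volatility there is no equation to which such a count applies. We replace it by a unique continuation theorem at the barrier, whose proof makes use of the systemic noise.
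\end{abstract}

\section{Introduction}

The way defaults cluster in time governs both the value of derivatives on a large credit portfolio and the systemic risk it carries. In a structural model an asset defaults when its value falls to a barrier. If the assets share a source of noise, the large portfolio limit is an SPDE on a half-space with a Dirichlet condition. This limit was derived for constant volatility in \cite{BHHJR}, and for stochastic volatility by Hambly and Kolliopoulos \cite{HK17,HK19}. In those models a default has no effect on the other assets. When each default lowers the values of the survivors, as in \cite{HLS,NS,LS21}, a positive fraction of the portfolio can be lost in an instant, and the limit equation has to be restarted. This paper asks whether such breakdowns can pile up.

We add contagion of strength $\alpha>0$ to the model of \cite{HK19}. The distance to default and the volatility factor of the $i$-th of $N$ assets satisfy
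\begin{equation}\label{eq:model}
\begin{aligned}
dX^i_t&=\Big(r-\tfrac12h^2(\sigma^i_t)\Big)dt+h(\sigma^i_t)\Big(\sqrt{1-\rho_1^2}\,dW^i_t+\rho_1\,dW^0_t\Big)-\alpha\,dL^N_t,\\
d\sigma^i_t&=k(\theta-\sigma^i_t)\,dt+\xi q(\sigma^i_t)\Big(\sqrt{1-\rho_2^2}\,dB^i_t+\rho_2\,dB^0_t\Big).
\end{aligned}
\end{equation}
Here $L^N_t$ is the proportion of the $X^i$ which have reached zero by time $t$. The systemic Brownian motions $W^0$ and $B^0$ may be correlated, and all the others are independent. We work directly with the limiting problem, in which $L^N$ is replaced by
\begin{equation}\label{eq:loss}
L_t=\mathbb P(\tau\le t\mid \cF^0_\infty),
\end{equation}
where $\tau$ is the default time of a representative asset and $\cF^0_\infty$ is the systemic information. Let $U_t(x)$ be the conditional density of the distance to default of the survivors just before time $t$. The size of a cascade is fixed by the physical jump rule of \cite{DIRT},
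\begin{equation}\label{eq:phys}
L_t-L_{t-}=\inf\Big\{y>0:\int_0^{\alpha y}U_t(x)\,dx<y\Big\},
\end{equation}
so $1/\alpha$ is the critical density at the barrier.

For constant volatility and $\rho_1=0$ this is the supercooled Stefan problem. Delarue, Nadtochiy and Shkolnikov \cite{DNS} developed its regularity theory and conjectured that the jumps do not accumulate. Munoz \cite{Mun} proved that the jump times, and more generally the singular times, are locally finite in $(0,\infty)$. His proof propagates the oscillations of the solution backwards in time, and uses estimates which come from the monotonicity of the boundary.

For constant volatility and $\rho_1\neq0$, Ledger and S\o jmark constructed solutions and showed that cascades occur with positive probability for every $\alpha$ when the assets start from a common point \cite{LS21}. They obtained uniqueness for weak feedback \cite{LS20}, and identified the problem with the supercooled Stefan problem with transport noise \cite{LS24}. Minimal solutions are studied in \cite{CRS,HPRRS,LS24}. These results leave room for accumulations of small jumps, and we know of no work which excludes them in the presence of systemic noise, even for constant coefficients.

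We treat \eqref{eq:model} for $0<|\rho_1|<1$ and $h$ H\"older continuous, bounded and bounded away from zero. The volatility factor may be an Ornstein--Uhlenbeck or a CIR process, and non-Markovian volatilities are also covered. For every $\alpha>0$ and every initial law we prove that, almost surely:
\begin{enumerate}
\item at every $t>0$ the boundary value $U_t(0+)$ is either $0$ or exactly $1/\alpha$ (Theorem~\ref{thm:dich});
\item whenever it is $1/\alpha$, the contact of $U_t$ with this level has finite order (Theorem~\ref{thm:order});
\item the times at which it is $1/\alpha$, which include all cascades, form a bounded set with no accumulation point in $(0,\infty)$, and a finite set if the initial density is subcritical near the barrier (Theorem~\ref{thm:main}).
\end{enumerate}
Thus, apart from isolated times, the loss is locally H\"older continuous and the Dirichlet condition holds pointwise.

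With stochastic volatility, $U_t$ is a mixture of densities which diffuse, and are transported by $W^0$, at different rates. It satisfies no closed parabolic equation, and nothing prevents new supercritical regions from appearing. We therefore argue differently. The density is a smooth function minus the Gaussian tails left by recently defaulted assets. Near a critical time the barrier moves faster than diffusion, so only the far parts of these tails are seen, and there the successive derivatives alternate in sign. An argument in the spirit of Descartes' rule of signs then isolates every critical time with contact of finite order.

The main work is to exclude contact of infinite order. In that case the alternating signs force the barrier to be faster than diffusion by a power. The systemic noise then speeds it up much further, because it is very unlikely to pause while the portfolio is almost critical. This places the density in a quasi-analytic class, so it is constant, which is absurd. The general idea of trading flatness against the speed of a free boundary appears, for the classical Stefan problem, in \cite{FRS}. We also use a form of Krylov's square root law \cite{Kry}.

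Section~2 gives the assumptions and the notion of solution. Section~3 collects estimates for the conditional densities. In Section~4 we determine the boundary value, in Section~5 we prove finite order of contact, and in Section~6 we show that the critical times are isolated. The proofs of existence and of three lemmas are in the appendix.

\section{The limiting system and its solutions}

Let $(\Omega,\cF,\{\cF_t\},\mathbb P)$ carry independent Brownian motions $W=W^0$ and $W^1$. The systemic information is a smaller filtration $\{\cF^0_t\}$ to which $W$ is adapted. Both filtrations satisfy the usual conditions, and $\mathbb E[\,\cdot\mid\cF^0_\infty]$ maps bounded $\cF_t$-measurable variables to $\cF^0_t$-measurable ones. The distance to default without contagion is $Z=f+N$, where
\[
f_t=Z_0+\int_0^tb_s\,ds+\int_0^t\lambda_s\,dW_s,\qquad N_t=\int_0^t\varsigma_s\,dW^1_s,\qquad V_t=\int_0^t\varsigma_s^2\,ds .
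\]

\begin{ass}\label{ass}
The variable $Z_0>0$ is $\cF_0$-measurable, the processes $b,\lambda,\varsigma$ are progressively measurable, and $W^1$ is independent of $\cF^0_\infty\vee\sigma(Z_0,b,\lambda,\varsigma)$. There are constants $c_0,C_0,\eta_0>0$ such that $|b|\le C_0$ and $c_0\le\lambda,\varsigma\le C_0$. On each bounded time interval, the $\eta_0$-H\"older seminorm $[\lambda]$ of $\lambda$ satisfies $\|[\lambda]\|_{L^p}\le Cp^C$ for some $C$ and all $p\ge1$.
\end{ass}

\begin{rem}
For \eqref{eq:model} take $\lambda=|\rho_1|h(\sigma^1)$ and $\varsigma=\sqrt{1-\rho_1^2}\,h(\sigma^1)$, changing the sign of $W^0$ if necessary. Let $h$ be as in the introduction, let $q^2(z)\le C(1+|z|)$, and let $\|\sigma^1_0\|_{L^p}\le Cp^C$. The Burkholder--Davis--Gundy inequality, with constant $C\sqrt p$, and Gronwall's lemma give $\|\sigma^1_t-\sigma^1_s\|_{L^p}\le Cp^C|t-s|^{1/2}$. Kolmogorov's criterion then gives Assumption~\ref{ass}. There is no restriction on the correlation of $W^0$ and $B^0$, and no Feller condition.
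\end{rem}

We call $e=(f,V,\lambda)$ the \emph{environment}, and write $\Pi$ for its regular conditional law given $\cF^0_\infty$. Let $\mathbb P^e$ be the law under which the environment is $e$ and $N$ is a continuous centred Gaussian process with independent increments and variance $V$. Put
\[
\Q=\alpha\int\mathbb P^e\,\Pi(de).
\]
This is $\alpha$ times the conditional law given $\cF^0_\infty$, a normalisation which makes the critical density equal to $1$. We write $\Q[\cdot]$ for integration against $\Q$, and $\Lambda=\alpha L$ for the position of the moving barrier. For non-decreasing right-continuous $\Lambda$, with $\Lambda_{0-}=0$, a path is \emph{killed} at $\tau=\inf\{t\ge0:Z_t\le\Lambda_t\}$. The path $Z$ itself continues after $\tau$.

\begin{defn}
A \emph{solution} is a non-decreasing, right-continuous, $\cF^0_t$-adapted process $\Lambda$ such that almost surely, for all $t\ge0$, we have $\Lambda_t=\Q(\tau\le t)$ and
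\begin{equation}\label{eq:min}
\Q(\tau\ge t,\ Z_t\le x)\ge x-\Lambda_{t-}\qquad\text{for all }x\in[\Lambda_{t-},\Lambda_t].
\end{equation}
\end{defn}

Condition \eqref{eq:min} says that no jump is larger than \eqref{eq:phys} prescribes. We will see that the two rules are then equal at all positive times. The next result follows from the monotone iteration of \cite{CRS,LS24}, and is proved in the appendix.

\begin{prop}\label{prop:exist}
Under Assumption~\ref{ass} a solution exists.
\end{prop}

From now on Assumption~\ref{ass} is in force and $\Lambda$ is an arbitrary solution.

\section{Analysis of the conditional densities}

We write $f_{s,t}=f_t-f_s$, and similarly for other processes, and $\partial=\partial_x$. The following lemma is proved in the appendix. Part (c) is a weak form of the square root law of \cite{Kry}.

\begin{lem}\label{lem:env}
There is $\eta\in(0,\frac14]$ such that almost surely the following hold on every interval $[0,t_1]$.
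\begin{enumerate}
\item[(a)] There are a function $K$ of the environment and $\gamma>0$ with $\int e^{K^\gamma}d\Pi<\infty$ and $|f_{s,t}-\lambda_sW_{s,t}|\le K(t-s)^{1/2+\eta}$ for all $s<t$.
\item[(b)] For all small $s$, all intervals $I$ of length at most $s$, and all $h>0$,
\[
\Q(\osc_If+\osc_IN\ge h)\le s^{-4}e^{-ch^2/s},\qquad \osc_IW\le2\sqrt{s\log(1/s)}.
\]
\item[(c)] For every $t>0$ we have $\liminf_{s\downarrow0}s^{-1/2}\osc_{[t-s,t]}W\le C$.
\end{enumerate}
\end{lem}

We now fix a realisation of the systemic information for which the lemma holds. Unless we say otherwise, all times lie in a fixed compact subinterval of $(0,\infty)$. The constants $c,C$ may depend on this interval and on the realisation.

For $r<t$ let $p^e_r(t,\cdot)$ be the continuous density of $Z_t$ on $\{\tau>r\}$ under $\mathbb P^e$, and let $u_r=\alpha\int p^e_r\,\Pi(de)$. These functions decrease in $r$, and are continuous in $(t,x)$ for $t>r$. For $r\le t$, their limits $p^e_{r-}$ and $u_{r-}$ from the left in $r$ are densities on $\{\tau\ge r\}$. We put
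\[
u(t,x)=u_{t-}(t,x),\qquad u^\partial(t)=u(t,\Lambda_{t-}),
\]
so that $\alpha U_t(x)=u(t,\Lambda_{t-}+x)$.

Let $g(\cdot\,;V)$ be the centred Gaussian density with variance $V$. Then $p^e_r(t,x)$ is $g(x-f_t;V_t)$ times the probability that a Gaussian bridge ending at $x$ stays above $\Lambda$ on $[0,r]$. This probability increases with $x$. Hence all the densities $p$ just defined satisfy
\begin{equation}\label{eq:mono}
0\le p\le C,\qquad p(t,x+h)\ge p(t,x)-Ch\quad(h\ge0).
\end{equation}
Being also upper semicontinuous, $u(t,\cdot)$ is right-continuous. By \eqref{eq:min}, $u^\partial(t)\ge1$ at every jump time.

Cauchy's estimate on a circle of radius $\sqrt{jV}$ gives, with $0^0=1$,
\begin{equation}\label{eq:gauss}
|\partial^jg(d;V)|\le C^{j+1}j^{j/2}V^{-(j+1)/2}e^{-d^2/4V}.
\end{equation}
Since $p^e_r(t,\cdot)$ is a bounded function convolved with a Gaussian of variance $V_{r,t}$,
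\begin{equation}\label{eq:der}
|\partial^jp^e_r(t,x)|\le C^{j+1}j^{j/2}(t-r)^{-j/2}.
\end{equation}
The strong Markov property at $\tau$ gives, for $r<r'<t$,
\begin{equation}\label{eq:rep}
\begin{aligned}
u_r(t,x)-u_{r'}(t,x)&=\Q\big[G(t,x);\ r<\tau\le r'\big],\\
G(t,x)&=g(x-Z_\tau-f_{\tau,t};V_{\tau,t}),
\end{aligned}
\end{equation}
where $Z_\tau\le\Lambda_\tau$. The same formula holds for each $p^e$.

We use two more elementary facts. If $U$ is a mixture of Gaussian densities with variances at least $c_0^2s$, then by the Cauchy--Schwarz inequality
\begin{equation}\label{eq:three}
U(x)^2\le e^{h^2/(c_0^2s)}\,U(x-h)\,U(x+h).
\end{equation}
If $t\in I$, and $\zeta\ge0$ depends only on $e$ and on the increments of $N$ over $I$, then
\begin{equation}\label{eq:ball}
\Q(x<Z_t\le x+\zeta)\le C\,\Q[\zeta].
\end{equation}
This holds because the value of $N$ at the left end of $I$ is an independent Gaussian variable. We apply it together with the bound $\Q[\osc_IZ]\le C(\osc_IW+|I|^{1/2})$, which follows from Lemma~\ref{lem:env}(a).

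Let $H(x)=\inf\{t:\Lambda_t\ge x\}$ be the time at which the barrier passes $x$.

\begin{lem}\label{lem:mass}
\begin{enumerate}
\item[(a)] For $x\le\Lambda_{t-}$ we have $\Q(\tau<t,\ Z_\tau>x)\le\Lambda_{t-}-x$.
\item[(b)] If $T<t$ and $W_t\le W_T$, then
\[
\int_{\Lambda_T}^{\Lambda_t}(1-u(T,x))\,dx\ge c_0(W_T-W_t)\,u(T,\Lambda_t)-C(t-T)^{1/2+\eta}.
\]
\item[(c)] Fix $\eps\in(0,\frac12)$. If $t-T>0$ is small and $h=(t-T)^{1/2-\eps}$, then for all $x$
\[
u_{T-}(t,x)\le u(T,x+h)+Ch,\qquad u(T,x)\le u_{T-}(t,x+h)+Ch .
\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) We may assume $0<x<\Lambda_{t-}$, so $H(x)<t$. By \eqref{eq:min}, the paths killed at or before $H(x)$, at positions not exceeding $x$, have mass at least $x$.

(b) Let $\Phi^e(x)=\mathbb P^e(\tau>T,\,Z_T\le x)$. Its density $p^e_{T-}(T,x)\mathbb I_{\{x\ge\Lambda_T\}}$ satisfies \eqref{eq:mono}. So for $x\ge\Lambda_T$ and all $\zeta\in\mathbb R$,
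\[
\Phi^e(x-\zeta)\ge\Phi^e(x)-\zeta\,p^e_{T-}(T,x)-C\zeta^2 .
\]
Now $\Lambda_t-\Lambda_T\ge\Q(\tau>T,\,Z_t\le\Lambda_t)=\Q[\Phi^e(\Lambda_t-Z_{T,t})]$. Under $\mathbb P^e$ the mean of $Z_{T,t}$ is at most $-c_0(W_T-W_t)+K(t-T)^{1/2+\eta}$. Also $\Q[Z_{T,t}^2]\le C(t-T)^{1/2+\eta}$. This gives (b).

(c) We have $u_{T-}(t,x)=\Q[p^e_{T-}(T,x-Z_{T,t})]$. Apply \eqref{eq:mono} on $\{|Z_{T,t}|\le h\}$. The complement has mass at most $h$ by Lemma~\ref{lem:env}(b).
\end{proof}

\section{The boundary value of the density}

Throughout this section $t_*>0$ and $x_*=\Lambda_{t_*-}$. We first show that the density can be positive at the barrier only if the barrier, seen from the paths, moves faster than diffusion.

\begin{lem}\label{lem:fast}
Let $u^\partial(t_*)>0$ and $A>0$. There is $s_0>0$ with the following property. For every $T\in[t_*-s_0,t_*]$ with $u^\partial(T)\ge u^\partial(t_*)$ and every $s\in(0,s_0]$, there is $\lambda\in[c_0,C_0]$ such that
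\begin{equation}\label{eq:fast}
\Lambda_{T-}-\Lambda_{T-s}-\lambda W_{T-s,T}\ge A\sqrt s .
\end{equation}
\end{lem}

\begin{proof}
Put $a=u^\partial(t_*)$, $x_T=\Lambda_{T-}$, $t=T-s$ and $A'=(A+1)/c_0$. Given $\eps>0$, choose $r<t_*$ with $u_r(t_*,x_*)<a+\eps$. Then $u_r\le a+2\eps$ near $(t_*,x_*)$. So for small $s_0$,
\begin{align*}
2\eps&\ge u_r(T,x_T)-u_t(T,x_T)\\
&\ge\alpha\iint_{x\le\Lambda_t}p^e_r(t,x)\,g(x_T-x-f_{t,T};V_{t,T})\,dx\,\Pi(de).
\end{align*}
By \eqref{eq:mono} we can choose $K_0$ so that the environments with $K>K_0$ contribute at most $a/4$ to $u_r(T,x_T)$.

Suppose that $x_T-\Lambda_t-f_{t,T}\le A'\sqrt{V_{t,T}}$ for all environments with $K\le K_0$. Restrict the inner integral to those $x$ for which the first argument of $g$ lies between $A'\sqrt{V_{t,T}}$ and $(A'+1)\sqrt{V_{t,T}}$. This set has Gaussian mass $c(A')>0$. On it $p^e_r(t,x)=p^e_r(T,x_T)+O(\sqrt s)$, because $p^e_r(t,\cdot)$ is Lipschitz by \eqref{eq:der}. For small $s_0$ we get $2\eps\ge c(A')a/2$, which is false if $\eps$ was chosen small enough.

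So the reverse inequality holds for some environment with $K\le K_0$. Once $K_0s_0^\eta\le1$, it gives \eqref{eq:fast} with $\lambda=\lambda_t$.
\end{proof}

\begin{thm}\label{thm:dich}
Almost surely $u^\partial(t)\in\{0,1\}$ for every $t>0$. Near any time at which $u^\partial=0$ we have
\begin{equation}\label{eq:holder}
\Lambda_t-\Lambda_s\le C\big(\sqrt{t-s}+\osc_{[s,t]}W\big),
\end{equation}
so that $\Lambda$ is H\"older continuous there of every order below $\frac12$.
\end{thm}

\begin{proof}
Let $a=u^\partial(t_*)$.

Suppose first that $a<1$. Then $\Lambda$ is continuous at $t_*$, and $u_r\le1-\eps$ near $(t_*,x_*)$ for some $r<t_*$ and $\eps>0$. We argue as in the weak feedback regime \cite{LS20}. A path killed in $(s,t]$ has $\Lambda_s<Z_s\le\Lambda_t+\osc_{[s,t]}Z$. So for $s<t$ near $t_*$, \eqref{eq:ball} gives
\[
\Lambda_t-\Lambda_s\le(1-\eps)(\Lambda_t-\Lambda_s)+C\big(\sqrt{t-s}+\osc_{[s,t]}W\big).
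\]
This proves \eqref{eq:holder}. By Lemma~\ref{lem:env}(c), the left side of \eqref{eq:fast} with $T=t_*$ is then at most $C\sqrt s$ along a sequence $s\to0$. Lemma~\ref{lem:fast} forces $a=0$.

Suppose now that $a>1$. Fix a large $B$, then a small $\eps$, and then $r<t_*$ with $u_r(t_*,x_*)\le a+\eps$. Take a small $s$ with $\osc_{[t_*-s,t_*]}W\le C\sqrt s$. The function $R=u_r(t_*,\cdot)-u_{t_*-s}(t_*,\cdot)$ is bounded, and $R(x_*)\le\eps$. By \eqref{eq:rep} and \eqref{eq:three}, $R\le Ce^{CB^2}\sqrt\eps$ on $[x_0,x_*]$, where $x_0=x_*-B\sqrt s$. Hence $u_{t_*-s}(t_*,\cdot)\ge(1+a)/2$ on this interval, and
\[
\Q(\tau>t_*-s,\ x_0<Z_{t_*}<x_*)\ge\tfrac12(1+a)B\sqrt s .
\]
All these paths are killed before $t_*$. By Lemma~\ref{lem:mass}(a), those with $Z_\tau>x_0$ have mass at most $B\sqrt s$. The others satisfy $x_0<Z_{t_*}\le x_0+\osc_{[t_*-s,t_*]}Z$, so they have mass at most $C\sqrt s$ by \eqref{eq:ball}. Thus $(a-1)B\le C$ with $C$ independent of $B$, a contradiction.
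\end{proof}

We call $\cC=\{t>0:u^\partial(t)=1\}$ the set of \emph{critical times}. It contains all positive jump times. At critical times Lemma~\ref{lem:fast} holds for all volatilities at once.

\begin{lem}\label{lem:all}
Let $t_*\in\cC$ and $A>0$. There is $s_0>0$ such that \eqref{eq:fast} holds for all $T\in\cC\cap[t_*-s_0,t_*]$, all $s\in(0,s_0]$ and all $\lambda\in[c_0,C_0]$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:fast} with a large constant $A_1$. Put $t=T-s$, $x_T=\Lambda_{T-}$, $y=x_T-\Lambda_t$ and $z=W_{t,T}$. If $z\le0$, then $y-\lambda z\ge(c_0/C_0)A_1\sqrt s$ for every $\lambda\in[c_0,C_0]$, as required.

Let $z>0$. Then $y\ge c_0z+A_1\sqrt s$. The same lemma at shorter lags shows that $\bar z=\max_{t\le t'\le T}W_{t',T}\le y/c_0$. Given $\eps>0$, choose $r$ with $u_r\le1+2\eps$ near $(t_*,x_*)$, and decrease $s_0$ accordingly. Let $\zeta=Ks^{1/2+\eta}+\osc_{[t,T]}N$.

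The paths killed in $(t,T)$ have mass $y$. We divide them into three groups.
\begin{itemize}
\item Those with $Z_T\le x_T$ satisfy $\Lambda_t<Z_t\le x_T-c_0z+\zeta$. Their mass is at most $(1+2\eps)(y-c_0z)+C\sqrt s$.
\item Those with $x_T<Z_T\le x_T+C_0\bar z$ have mass at most $3\eps C_0\bar z$. Indeed, by \eqref{eq:mono} their density at time $T$ is at most $u_r(T,x)-u(T,x)\le3\eps$.
\item The rest satisfy $x_T+C_0\bar z<Z_T\le x_T+C_0\bar z+\zeta$. Their mass is at most $C\sqrt s$.
\end{itemize}
Adding up gives $z\le C\eps y+C\sqrt s$, with $C$ independent of $\eps$ and $A_1$. For small $\eps$ we get $y-C_0z\ge y/2-C\sqrt s\ge(A_1/2-C)\sqrt s$.
\end{proof}

We now turn this into information on the signs of derivatives. The zeros of the monic Hermite polynomial of degree $j$ lie in $[-2\sqrt j,2\sqrt j]$. Therefore
\begin{equation}\label{eq:herm}
(-\partial)^jg(d;V)\ge j^{j/2}V^{-j/2}g(d;V)\qquad\text{if }d\ge4\sqrt{jV}.
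\end{equation}
Call a path with $\tau<t$ \emph{typical} at time $t$ if $K\le(t-\tau)^{-\eta}$. For such a path $|f_{\tau,t}-\lambda_\tau W_{\tau,t}|\le\sqrt{t-\tau}$. Fix $t_*\in\cC$ and an integer $J$. By Lemma~\ref{lem:all} there is $s_0>0$ such that
\begin{equation}\label{eq:sign}
(-\partial)^jG(T,x)\ge V_{\tau,T}^{-j/2}\,G(T,x)\qquad(0\le j\le J)
\end{equation}
whenever $T\in\cC\cap[t_*-s_0,t_*]$, $x\ge\Lambda_{T-}$, and the path is typical with $T-s_0\le\tau<T$. For an atypical path, $(t-\tau)^{-1}\le K^{1/\eta}$. So \eqref{eq:gauss} gives, for all $j$, $n$ and $t$,
\begin{equation}\label{eq:atyp}
\Q\Big[\sup_x|\partial^jG(t,x)|;\ t-s\le\tau<t,\ \text{atypical}\Big]\le C_{j,n}\,s^n .
\end{equation}
It follows from \eqref{eq:rep} that the limits
\[
a_j=\lim_{r\uparrow t_*}(-\partial)^j(u_r-1)(t_*,x_*)\in[-\infty,\infty)
\]
exist, with $a_0=0$, and that
\begin{equation}\label{eq:aj}
a_j=(-\partial)^j(u_r-1)(t_*,x_*)-\Q\big[(-\partial)^jG(t_*,x_*);\ r<\tau<t_*\big].
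\end{equation}

\section{Finite order of contact at critical times}

This section proves the unique continuation property.

\begin{thm}\label{thm:order}
Almost surely, at every $t_*\in\cC$ we have $a_j\ne0$ for some $j\ge1$. If $k$ is the least such $j$, then on a right neighbourhood of $x_*=\Lambda_{t_*-}$ the function $u(t_*,\cdot)$ is monotone and $|u(t_*,x)-1|\ge c(x-x_*)^k$.
\end{thm}

We need two lemmas, both proved in the appendix. The first turns speed of the barrier into smoothness of the density.

\begin{lem}\label{lem:smooth}
Let $\psi(s)=s^\nu$ with $\nu\in(0,\frac12)$, or let $\psi(s)=1/\log(1/s)$. Suppose that $x_*\ge\Lambda_{t_*-}$ and that $x_*-\Lambda_{t_*-s}\ge\psi(s)$ for $0<s\le s_0$, where $s_0$ is small. For suitable $c$ and $C$ put
\[
\omega(s)=e^{-c\psi(s)^2/s},\qquad M_j=C^{j+1}j^{j/2}\sup_{s\le s_0}s^{-(j+1)/2}\omega(s).
\]
Then for $r\in[t_*-s_0,t_*]$ and $x\ge(x_*+\Lambda_{r-})/2$:
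\begin{enumerate}
\item[(a)] $|\partial^ju_{r-}(t_*,x)|\le M_j$;
\item[(b)] $|\partial^j(u_{r-}-u_{t_*-})(t_*,x_*)|\le M_j\,\omega(t_*-r)$ if $r<t_*$;
\item[(c)] if $r<t_*$, then outside a set of environments of $\Pi$-measure at most $C\omega(t_*-r)$ we have $|\partial^jp^e_{r-}(t,x)|\le J_e$ for $j\le2$ and $t\in[r,t_*]$. Here $J_e$ does not depend on $r$, and has finite moments of all orders under $\Pi$.
\end{enumerate}
\end{lem}

For $\psi(s)=1/\log(1/s)$, the supremum is attained where $1/s\le Cj\log^2j$, so $M_j\le C^{j+1}(j\log j)^j$ for $j\ge2$. By the Denjoy--Carleman theorem \cite[Theorem 19.11]{Rud}, a bounded smooth function on $[x_*,\infty)$ with these derivative bounds is zero if it vanishes to infinite order at $x_*$. Since $u(t_*,\cdot)$ is integrable, we conclude that
\begin{equation}\label{eq:DC}
\begin{gathered}
\text{if $x_*-\Lambda_{t_*-s}\ge1/\log(1/s)$ for all small $s$, then}\\
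\text{$u(t_*,\cdot)-1$ does not vanish to infinite order at $x_*$.}
\end{gathered}
\end{equation}

The second lemma says that the systemic noise does not pause at moments when few killed paths are left above the barrier. For $y>0$ and $z\in\mathbb R$, put $r=H(z-4y)$. For $t\ge r$ define
\begin{equation}\label{eq:layer}
\ell_t=\Q(r\le\tau\le t,\ Z_t>\Lambda_t)=\Lambda_t-\Lambda_{r-}-\Q(\tau\ge r,\ Z_t\le\Lambda_t).
\end{equation}
This process is non-negative, $\cF^0_t$-adapted, and right-continuous on $t>0$.

\begin{lem}\label{lem:pause}
Almost surely, for all positive integers $n,P,C_1$ and all $c_1>0$, the following holds for all sufficiently small dyadic $y$. There are no $z\in(y/P)\mathbb Z$, $\delta>0$, $\theta\in(0,y]$ and finite times $0<H(z)\le S_1<\dots<S_{n+1}$ such that
\begin{enumerate}
\item[(i)] $(\delta/\sqrt\theta)^n\le y\,\theta^{c_1}$;
\item[(ii)] $\ell_{S_i}\le\delta$ and $S_{i+1}-S_i\ge\theta$ for $i\le n$;
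\item[(iii)] $W_{S,t}\ge-C_1\big(\ell_S+\delta+(t-S)^{1/2+\eta}\big)$ whenever $H(z)\le S\le t<S_{n+1}$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
The second assertion follows from the first. Lemma~\ref{lem:smooth}(a), applied at points to the right of $x_*$, shows that $u(t_*,\cdot)$ is smooth on $(x_*,\infty)$ and that its derivatives are the limits of those of $u_r(t_*,\cdot)$. By \eqref{eq:sign}, for typical paths $(-\partial)^jG(t_*,x)$ increases as $x\downarrow x_*$. So \eqref{eq:rep}, \eqref{eq:atyp} and monotone convergence give $(-\partial)^j(u-1)(t_*,x)\to a_j$. It remains to integrate $k-1$ and $k$ times.

Suppose then that $a_j=0$ for all $j$. Put
\[
D(s)=x_*-\Lambda_{t_*-s},\qquad\kappa(s)=D(s)^2/s,\qquad R(s)=u_{t_*-s}(t_*,x_*)-1 .
\]
By \eqref{eq:aj}, $R(s)=\Q[G(t_*,x_*);\ t_*-s<\tau<t_*]$.

\medskip\noindent\emph{Step 1: $D(s)\ge s^\nu$ for some $\nu<\frac12$ and all small $s$.}

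We first show that, for some constant $B$ and all small $s$,
\begin{equation}\label{eq:LB}
R(Bs)\ge\exp\big(-C\kappa(s)-C\log(1/s)\big).
\end{equation}
Write $w_s=u_{t_*-s}(t_*,\cdot)$ and $h=2D(s)+A\sqrt{s\log(1/s)}$. The survivors at time $t_*-s$ lie above $x_*-h/2$. So for large $A$, Lemma~\ref{lem:env}(b) gives $w_s(x_*-h)\le e^{-ch^2/s}$. On the other hand $w_{Bs}(x_*)\ge1$, so \eqref{eq:three} gives $w_{Bs}(x_*-h)\ge c\,e^{-Ch^2/(Bs)}$. For large $B$, therefore, $(w_{Bs}-w_s)(x_*-h)\ge e^{-ch^2/s}$. Applying \eqref{eq:three} to $w_{Bs}-w_s$ at the point $x_*-h$ yields \eqref{eq:LB}.

Since each $a_j$ is finite, \eqref{eq:sign}--\eqref{eq:aj} give $R(s)\le C_js^{j/2}$ for every $j$. By \eqref{eq:LB},
\begin{equation}\label{eq:log}
\kappa(s)/\log(1/s)\to\infty\qquad\text{as }s\downarrow0 .
\end{equation}

Choose $\gamma'>0$ such that $\Pi(K>s^{-\eta})\le e^{-s^{-\gamma'}}$ for small $s$. Call $(j,s_1)$ \emph{admissible} if $1\le j\le s_1^{-\gamma'/2}$ and $\kappa(s)\ge64C_0^2\,j$ for all $s\le s_1$. Take such a pair with $s_1$ small, and a typical path with $t_*-\tau=s<s_1$. By \eqref{eq:log} and Lemma~\ref{lem:env}(b),
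\[
x_*-Z_\tau-f_{\tau,t_*}\ge D(s)/2\ge4\sqrt{jV_{\tau,t_*}},
\]
so \eqref{eq:herm} applies. We use $a_j=0$ in \eqref{eq:aj} with $r=t_*-s_1$, and bound the other terms by \eqref{eq:der} and \eqref{eq:gauss}. This gives
\begin{align*}
&\Q\big[V_{\tau,t_*}^{-j/2}G(t_*,x_*);\ t_*-s_1<\tau<t_*,\ \text{typical}\big]\\
&\qquad\le C^{j+1}\Big(s_1^{-j/2}+\sum_{s\in s_12^{-\mathbb N}}s^{-(j+1)/2}e^{-s^{-\gamma'}}\Big)\le2C^{j+1}s_1^{-j/2},
\end{align*}
where $0\in\mathbb N$. Hence $R(s)\le C(Cs/s_1)^{j/2}+e^{-s^{-\gamma'}/2}$ for $s\le s_1$. With \eqref{eq:LB} and \eqref{eq:log} we obtain
\[
\kappa(s)\ge c\min\big\{j\log(cs_1/s),\ s^{-\gamma'}\big\}\qquad(s\le cs_1),
\]
where $c$ does not depend on $(j,s_1)$. So there is a constant $B_1\ge4^{1/\gamma'}$ such that $(2j,s_1/B_1)$ is again admissible. The pair $(1,s_1)$ is admissible for small $s_1$. By induction $\kappa(s)\ge2^n$ for $s\le s_1B_1^{-n}$, which proves the claim.

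\medskip\noindent\emph{Step 2: flatness to the left of $x_*$.}

In Steps 2--4 we assume that $D(s)\ge s^\nu$ for small $s$, where $\nu\in(0,\frac12)$ is arbitrary, and we put $\beta=1/\nu-2$. Let $y$ be small and dyadic, let $z\in[x_*-y,x_*)$, and let $r=H(z-4y)$. Then $\Lambda_{r-}\le x_*-4y$ and $t_*-r\le(5y)^{1/\nu}$. We write
\[
m=\exp(-cy^{-\beta}),
\]
where $c>0$ will be decreased finitely many times. In particular $\omega(t_*-r)\le m$.

In Lemma~\ref{lem:smooth} we now have $M_j/j!\le C^{j+1}j^{j/\beta}$. Expand $u_{r-}(t_*,\cdot)-1$ about $x_*$ to an order $j$ which is a small multiple of $y^{-\beta}$. As all the $a_i$ vanish, part (b) of the lemma bounds the coefficients, and part (a) bounds the remainder. We obtain
\begin{equation}\label{eq:flat}
|u_{r-}(t_*,x)-1|\le m\qquad\text{for }x\in[x_*-y,x_*].
\end{equation}

\medskip\noindent\emph{Step 3: a constraint on the noise.}

Let $\Phi(t,x)=\Q(\tau\ge r,\,Z_t\le x)$. For $r\le S\le t\le t_*$ and $x\in[x_*-y,x_*]$ we claim that
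\begin{align}
|u_{r-}(t,x)-u_{r-}(S,x)|&\le C\big(|W_{S,t}|+(t-S)^{1/2+\eta}+m\big),\label{eq:tv}\\
\Phi(t,x)-\Phi(S,x)&=-\Gamma\,W_{S,t}+O\big((t-S)^{1/2+\eta}+m\big),\label{eq:tv2}
\end{align}
where $\Gamma=\alpha\int\lambda_S\,p^e_{r-}(S,x)\,\Pi(de)$.

In each environment, the density and the distribution function at $(t,x)$ are the means of those at $(S,x-Z_{S,t})$. We expand about $x$ to first order, bounding the remainder by $J_eZ_{S,t}^2$ using Lemma~\ref{lem:smooth}(c). The mean of $Z_{S,t}$ is given by Lemma~\ref{lem:env}(a). The exceptional environments and the event $\{|Z_{S,t}|>y\}$ contribute $O(m)$, by Lemma~\ref{lem:env}(b) and the Cauchy--Schwarz inequality. This proves the claim. By \eqref{eq:flat} and \eqref{eq:tv}, $c_0/2\le\Gamma\le2C_0$.

Now let $t_*-H(z)\le s\le y^{1/\nu}$ and $H(z)\le S\le t<t_*$. By \eqref{eq:layer} and \eqref{eq:tv2} at $x=\Lambda_t$,
\begin{equation}\label{eq:bal}
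\ell_t-\ell_S=\int_{\Lambda_S}^{\Lambda_t}(1-u_{r-}(S,x))\,dx+\Gamma\,W_{S,t}+O\big((t-S)^{1/2+\eta}+m\big).
\end{equation}
Put $\Delta=\sup_{[x_*-y,x_*]}|1-u_{r-}(S,\cdot)|$. Then \eqref{eq:flat} and \eqref{eq:tv} give $\Delta\le C(|W_{S,t_*}|+s^{1/2+\eta}+m)$.

A path counted in $\ell_{t_*-}$ must rise by at least $(t_*-\tau)^\nu$ after being killed. So $\ell_{t_*-}\le m$ by Lemma~\ref{lem:env}(b), summed over dyadic lags. Letting $t\uparrow t_*$ in \eqref{eq:bal} gives $|W_{S,t_*}|\le C(\ell_S+y\Delta+s^{1/2+\eta}+m)$. As $y$ is small, $\Delta\le C(\ell_S+s^{1/2+\eta}+m)$. Substituting this in \eqref{eq:bal} and using $\ell_t\ge0$, we find
\begin{equation}\label{eq:key}
W_{S,t}\ge-C\big(\ell_S+m+y\,s^{1/2+\eta}+(t-S)^{1/2+\eta}\big).
\end{equation}

\medskip\noindent\emph{Step 4: acceleration of the barrier.}

Fix an integer $P$, and suppose that $z\in(y/P)\mathbb Z$ and $z'=z+y/P<x_*$. We claim that for small $y$,
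\begin{equation}\label{eq:acc}
t_*-H(z)\le s,\quad m\le s\le y^{1/\nu}\quad\Longrightarrow\quad t_*-H(z')\le s^{1+\eta}.
\end{equation}
Put $\delta_*=y\,s^{1/2+\eta}$, so that $\delta_*\ge m$. By \eqref{eq:key}, condition (iii) of Lemma~\ref{lem:pause} holds with $S_{n+1}=t_*$ for every $\delta\ge\delta_*$. Fix $\eps\in(0,\frac1{20})$ and $c_2>0$ with $(1-\nu)(1-\eps)>\frac12+2c_2$.

Say that $[a,a']\subset[z,z']$ is \emph{crossed in time $\theta$} if $H(a')-H(a)\le\theta$. Suppose this holds with $0<\theta\le s$, and that $a'-a$ is a fixed multiple of $y$. We show that some $S\in[H(a),H(a')]$ has
\begin{equation}\label{eq:thin}
\ell_S\le(\theta/y)^{1-\eps}+m .
\end{equation}
Let $v=(a'-a)/(2\theta)$, which is large, and let $S$ maximise $\Lambda_t-vt$ over $[H(a),H(a')]$. Then $\Lambda_S\ge(a+a')/2$, and $\Lambda_S-\Lambda_t\ge v(S-t)$ for $H(a)\le t\le S$. We apply Lemma~\ref{lem:env}(b) to the paths counted in $\ell_S$.
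\begin{itemize}
\item Those killed before $H(a)$ have risen by $(a'-a)/2$ within time $t_*-r$. Their mass is at most $m$.
\item Those killed later, with $S-\tau\ge v^{-2+\eps/2}$, have risen by $v(S-\tau)$. Their mass is at most $1/v$.
\item The others, apart from a set of mass $1/v$, lie within $v^{-1+\eps/2}$ of $\Lambda_S$. By \eqref{eq:mono} their mass is at most $Cv^{-1+\eps/2}$.
\end{itemize}
This proves \eqref{eq:thin}.

Next suppose in addition that $(\theta/y)^{1-\eps}>\delta_*$. Put $\delta=2(\theta/y)^{1-\eps}$ and $\theta'=\theta^{1+2c_2}$. Since $y\ge\theta^\nu$, we have $\delta/\sqrt{\theta'}\le\theta^{c_2}$. So $(\delta/\sqrt{\theta'})^n\le y\theta'$ for a fixed integer $n\ge3/c_2$. Divide $[a,a']$ into $2n$ equal parts, and suppose that none of them is crossed in time $\theta'$. By \eqref{eq:thin}, the odd-numbered parts supply times $S_1,\dots,S_n$ with $\ell_{S_i}\le\delta$. The even-numbered parts separate these times from each other, and from $t_*$, by at least $\theta'$. This contradicts Lemma~\ref{lem:pause}. So one of the parts is crossed in time $\theta'$.

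We start from $[z,z']$ and $\theta=s$, and repeat this subdivision until $(\theta/y)^{1-\eps}\le\delta_*$. If $s\le y^{20}$, that inequality holds at once. Otherwise $\delta_*\ge y^{16}$, and it holds as soon as $\theta\le y^{20}$. In both cases the number of subdivisions is bounded independently of $y$. By \eqref{eq:thin} there is then a time $S_1\in[H(z),H(z')]$ with $\ell_{S_1}\le2\delta_*$.

If \eqref{eq:acc} failed, we would have $t_*-S_1\ge\theta:=s^{1+\eta}$, while $2\delta_*/\sqrt\theta=2y\,s^{\eta/2}\le y\,\theta^{\eta/4}$. This contradicts Lemma~\ref{lem:pause} with $n=1$, and proves \eqref{eq:acc}.

Finally choose $P$ even with $(1+\eta)^{P/2-1}\ge4$, and apply \eqref{eq:acc} at successive grid points between $x_*-y$ and $x_*-y/2$. With $s(y)=t_*-H(x_*-y)$ we get $s(y/2)\le\max\{s(y)^4,m\}$. By induction over dyadic $y$, and monotonicity in between,
\begin{equation}\label{eq:sy}
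s(y)\le\exp\big(-c\,y^{-\min(\beta,2)}\big)\qquad\text{for all small }y .
\end{equation}

\medskip\noindent\emph{Step 5: conclusion.}

By Step 1, \eqref{eq:sy} holds for some $\beta>0$. It follows that $D(s)\ge s^{1/4}$ for small $s$. We may therefore repeat Steps 2--4 with $\nu=\frac14$ and $\beta=2$. This gives $s(y)\le e^{-1/y}$, and hence $D(s)\ge1/\log(1/s)$. By Lemma~\ref{lem:smooth}(b), the derivatives of $u(t_*,\cdot)-1$ at $x_*$ are $(-1)^ja_j=0$. This contradicts \eqref{eq:DC}.
\end{proof}

\section{Finiteness of the number of cascades}

We can now prove the main result.

\begin{thm}\label{thm:main}
Let Assumption~\ref{ass} hold, let $\alpha>0$, and let $\Lambda=\alpha L$ be any solution. Almost surely:
\begin{enumerate}
\item the set $\cC$, which contains all positive jump times of $L$, lies in $(0,\alpha^2/(2\pi c_0^2)]$ and has no accumulation point in $(0,\infty)$;
\item at every $t>0$ outside $\cC$ we have $U_t(0+)=0$, and $L$ is H\"older continuous near $t$ of every order below $\frac12$;
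\item the physical jump rule \eqref{eq:phys} holds at every $t>0$.
\end{enumerate}
Suppose in addition that, conditionally on $\cF^0_\infty\vee\sigma(b,\lambda,\varsigma)$, the law of $Z_0$ restricted to some interval $(0,x_0)$ has a density bounded by a constant smaller than $1/\alpha$. Then almost surely $\cC$ is finite, and $L$ has finitely many jumps on $[0,\infty)$.
\end{thm}

\begin{proof}
Part 2 is Theorem~\ref{thm:dich}. The bound on $\cC$ follows from $u(t,x)\le\alpha(2\pi c_0^2t)^{-1/2}$.

We have $u^\partial(t)=\inf u_r(t,\Lambda_{t-})$, with the infimum over rational $r<t$. So $\cC$ is progressively measurable. It is closed in $(0,\infty)$, because each $u_r$ is continuous and $\cC$ contains the jump times. Fix a rational $t_0>0$, and define stopping times
\[
T_1=\inf\big(\cC\cap[t_0,\infty)\big),\qquad T_{n+1}=\inf\big(\cC\cap(T_n,\infty)\big).
\]
We must show that $T_{n+1}>T_n$ when $T_n$ is finite, and that $T_n\to\infty$.

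Call $T$ \emph{$(\eps,s_0)$-regular} if for every $s\in(0,s_0]$ there is $t\in(T,T+s)$ with $W_T-W_t\ge s^{1/2+\eps}$. By the reflection principle, summed over dyadic $s$, a stopping time is finite but not regular with probability at most $C_\eps s_0^\eps$. Fatou's lemma then gives the following almost surely, for every rational $\eps\in(0,\eta)$. Each finite $T_n$ is $(\eps,s_0)$-regular for some $s_0$. If all the $T_n$ are finite, infinitely many of them are $(\eps,s_0)$-regular with one and the same $s_0$.

Let $T$ be regular, let $s$ be small, and put $I=[\Lambda_T,\Lambda_{(T+s)-}]$. If $u(T,\cdot)\ge\frac12$ on $I$, then Lemma~\ref{lem:mass}(b) gives
\begin{equation}\label{eq:push}
c\,s^{1/2+\eps}\le|I|\,\sup_I\,(1-u(T,\cdot)).
\end{equation}

\medskip\noindent\emph{No accumulation from the right.}
Let $T=T_n<\infty$, $z=\Lambda_T$ and $\phi=u(T,\cdot)-1$.

If $\phi(z)<0$, then $u_r<1$ near $(T,z)$ for some $r<T$. So there are no critical times immediately after $T$.

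If $\phi(z)\ge0$, then \eqref{eq:push} shows that $\phi$ takes negative values arbitrarily close to $z$ on its right. In particular $\phi(z)=0$. On a right neighbourhood of $z$, the function $\phi$ is then decreasing and satisfies $\phi(z+y)\le-cy^k$ for some $k\ge1$. This follows from Theorem~\ref{thm:order} if $\Lambda$ does not jump at $T$, and from \eqref{eq:DC} with $x_*=z$ if it does. Choose $\eps$ with $4\eps(k+1)<1$.

Suppose that $T+s\in\cC$ with $s$ small. Put $y=\Lambda_{(T+s)-}-z$, $\mu=-\phi(z+y)$ and $h=s^{1/2-\eps}$. By \eqref{eq:push}, $y>0$ and $h\le C(y\mu)^{1-4\eps}$. By Lemma~\ref{lem:mass}(c),
\[
1\le u_{T-}(T+s,z+y)\le1+\phi(z+y+h)+Ch\le1-\mu+Ch .
\]
Thus $\mu\le C(y\mu)^{1-4\eps}$. As $\mu\ge cy^k$, this is impossible for small $y$. Hence $T_{n+1}>T_n$.

In every case $\phi<0$ immediately to the right of $\Lambda_T$. With \eqref{eq:min}, this gives \eqref{eq:phys} at $T$. Outside $\cC$ both sides of \eqref{eq:phys} vanish, so part 3 will follow from part 1.

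\medskip\noindent\emph{No accumulation from the left.}
Suppose that $T_n\uparrow t_*<\infty$. Then $t_*\in\cC$. Let $x_*=\Lambda_{t_*-}$, let $k$ be given by Theorem~\ref{thm:order}, and choose $\eps$ with $4\eps(2k+1)<\frac12$. Take $T=T_n$ regular with $n$ large; the constants below do not depend on $n$. Put
\[
s=t_*-T,\qquad h=s^{1/2-\eps},\qquad\phi=u(T,\cdot)-1,
\]
and let $x_1=\inf\{x\ge\Lambda_{T-}:\phi(x)<0\}$. We have just seen that $x_1\le\Lambda_T$. By \eqref{eq:mono} and right-continuity, $\phi(x_1)=0$.

By \eqref{eq:rep}, \eqref{eq:sign} and \eqref{eq:atyp} with $j=2$, the function $\phi(x)-C(x-x_1)^2$ is concave on $[x_1,\infty)$. It vanishes at $x_1$ and takes negative values arbitrarily close to $x_1$. Therefore
\begin{equation}\label{eq:conc}
\phi(x_1+w)\le Cw^2\qquad(w\ge0).
\end{equation}

Put $y_1=x_*-x_1$, which tends to $0$ as $n\to\infty$, and $\mu=\max\{y_1^{2k},\ \sup_{[x_1,x_*]}(-\phi)\}$. By \eqref{eq:mono}, $\mu\le Cy_1$. By \eqref{eq:push}, $y_1>0$ and
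\begin{equation}\label{eq:hsmall}
h\le C(y_1\mu)^{1-4\eps}\le y_1^{1/2}\mu .
\end{equation}
Consider the function
\[
F(y)=u_{T-}(t_*,x_*-y)-1,\qquad0\le y\le y_2:=y_1-h .
\]
It has the following properties.
\begin{itemize}
\item $F(y_2)\ge-Ch$, by Lemma~\ref{lem:mass}(c).
\item $F^{(j)}(0)\ge-h$ for $j<k$, by \eqref{eq:sign}--\eqref{eq:aj}, since $a_j=0$.
\item $F^{(k)}(0)\to a_k\ne0$ as $n\to\infty$.
\item $F^{(k+1)}\le C$ and $F^{(k+2)}\le C$ on $[0,y_2]$.
\end{itemize}
To check the last property, apply Lemma~\ref{lem:all} at $T$ with a large $A$, and fix $r<t_*$ close to $t_*$, independently of $n$. Let $x\ge x_1+h$, and take a path with $r<\tau<T$ which is typical at time $t_*$. Then
\[
x-Z_\tau-f_{\tau,t_*}\ge A\sqrt{T-\tau}+h-C_0|W_{T,t_*}|-\sqrt{t_*-\tau}\ge(A-1)\sqrt{t_*-\tau},
\]
because $h-C_0|W_{T,t_*}|\ge A\sqrt s$ for large $n$. So $(-\partial)^jG(t_*,x)\ge0$ for $j\le k+2$ by \eqref{eq:herm}. The property now follows from \eqref{eq:der}, \eqref{eq:rep} and \eqref{eq:atyp}.

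Let $\tilde F(y)=F(y)+h\sum_{j<k}y^j$, so that $\tilde F^{(j)}(0)\ge0$ for $j<k$. Put $p=k+\frac12$ if $a_k>0$, and $p=k-\frac12$ if $a_k<0$. Taylor's formula gives
\begin{align*}
y\tilde F'(y)-p\tilde F(y)&=\sum_{j=0}^{k+1}(j-p)\tilde F^{(j)}(0)\frac{y^j}{j!}\\
&\quad+\int_0^yF^{(k+2)}(w)\frac{(y-w)^k}{(k+1)!}\big((k+1)y-p(y-w)\big)\,dw .
\end{align*}
The terms with $j<k$ are non-positive, and the term with $j=k$ is at most $-cy^k$. The kernel of the integral is non-negative, so the remaining terms are at most $Cy^{k+1}$. Thus $(y^{-p}\tilde F)'\le-cy^{k-p-1}$ on $(0,y_2]$. Integrating from $y$ to $y_2$, we obtain
\begin{equation}\label{eq:Flow}
\begin{aligned}
F(y)&\ge-Ch&&\text{for }0\le y\le y_2,\\
F(y)&\ge c\,y_1^{k-1}(y_2-y)-Ch&&\text{for }y_2/2\le y\le y_2 .
\end{aligned}
\end{equation}

We transfer these bounds back to time $T$ using Lemma~\ref{lem:mass}(c). The first gives $\phi\ge-Ch$ on $[x_1+2h,x_*]$, and \eqref{eq:mono} gives the same on $[x_1,x_1+2h]$. In view of \eqref{eq:hsmall}, this forces $\mu=y_1^{2k}$ and $h\le y_1^{2k+1/2}$. Now take $w=y_1^k/4$ and $y=y_2-w$ in the second bound. With \eqref{eq:conc} we get
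\[
c\,y_1^{2k-1}-Ch\le\phi(x_1+w+2h)\le Cy_1^{2k}.
\]
This is false for large $n$. Hence $T_n\to\infty$, and part 1 is proved.

\medskip\noindent\emph{Small times.}
Under the additional assumption, \eqref{eq:min} gives $\Lambda_0=0$. So $\Lambda_t\le x_0/2$ for small $t$. Consider the density of $Z_t$ under $\Q$ at a point $x\le x_0/2$. The paths with $Z_0<x_0$ contribute at most a constant smaller than $1$. By Lemma~\ref{lem:env}(b), the others contribute at most $t^{-5}e^{-c/t}$. Thus $\cC$ is bounded away from $0$, and is therefore finite.
\end{proof}

\begin{rem}
For constant $b$, $\lambda$ and $\varsigma$, the theorem says that the freezing front of the supercooled Stefan problem with transport noise has locally finitely many jumps in $(0,\infty)$. The lower bound on $\lambda$ is used in an essential way, so we do not recover the theorem of \cite{Mun} for $\lambda=0$. The proof gives no bound on the number of cascades, and it does not cover functions $h$ in \eqref{eq:model} which vanish or are unbounded.
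\end{rem}

\appendix
\section{Proofs of auxiliary results}

\subsection{Proof of Proposition~\ref{prop:exist}}

For a barrier $\Lambda$ with killing time $\tau^\Lambda$, put $\mathcal G[\Lambda]_t=\Q(\tau^\Lambda\le t)$. The map $\mathcal G$ is monotone and preserves adaptedness. Let $\Lambda^0=0$, $\Lambda^{n+1}=\mathcal G[\Lambda^n]$, and $\Lambda_t=\lim_{t'\downarrow t}\lim_n\Lambda^n_{t'}$. By monotonicity and right-continuity, $\mathcal G[\Lambda]\ge\Lambda$.

For the converse, note that $\tau=\tau^\Lambda$ is a stopping time. By the law of the iterated logarithm there are almost surely times $t'\downarrow\tau$ with $Z_{t'}<Z_\tau\le\lim_n\Lambda^n_{t'}$. Hence $\tau^{\Lambda^n}\downarrow\tau$, which gives $\mathcal G[\Lambda]\le\Lambda$.

By construction, $\Lambda$ lies pathwise below every non-negative barrier $\tilde\Lambda$ with $\mathcal G[\tilde\Lambda]\le\tilde\Lambda$. Suppose that \eqref{eq:min} fails at $(t,x)$. Then $x<\Lambda_t$, since equality holds at $x=\Lambda_t$. Let $\tilde\Lambda$ equal $\Lambda$ on $[0,t)$, $x$ on $[t,t+\eps)$, and $\alpha$ afterwards. On $[t,t+\eps)$ we have
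\[
\mathcal G[\tilde\Lambda]\le\Lambda_{t-}+\Q\Big(\tau\ge t,\ \min_{[t,t+\eps]}Z\le x\Big),
\]
which is less than $x$ for small $\eps$. So $\mathcal G[\tilde\Lambda]\le\tilde\Lambda$, and therefore $\Lambda_t\le x$, a contradiction. \qed

\subsection{Proof of Lemma~\ref{lem:env}}

Let $\eta=\min(\eta_0/2,1/4)$. Let $I$ range over the intervals $[i2^{-n},(i+2)2^{-n}]$ which meet $[0,t_1]$, and let $t_I$ be the left end of $I$.

(a) Put $R_I=\sup_{t\in I}|\int_{t_I}^t(\lambda_v-\lambda_{t_I})\,dW_v|$. The Burkholder--Davis--Gundy inequality gives $\|R_I\|_{L^p}\le Cp^C|I|^{1/2+\eta_0}$. Summing $p$-th powers for $p\ge2/\eta$, we find $\|\sup_IR_I|I|^{-1/2-\eta}\|_{L^p}\le Cp^C$. Every $[s,t]$ lies in some $I$ with $|I|\le4(t-s)$, and then
\[
|f_{s,t}-\lambda_sW_{s,t}|\le C_0(t-s)+2R_I+[\lambda]\,|I|^{\eta_0}|W_{s,t}| .
\]
The $(\frac12-\eta)$-H\"older norm of $W$ has Gaussian tails. So the best constant $K$ satisfies $\|K\|_{L^p}\le Cp^C$, and $\mathbb Ee^{K^\gamma}<\infty$ for some $\gamma>0$. Its conditional expectation is then finite almost surely.

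(b) The coefficients are bounded, so $\mathbb E\exp\big(c(\osc_If+\osc_IN)^2/|I|\big)\le C$. By Markov's inequality and the Borel--Cantelli lemma, the conditional expectation given $\cF^0_\infty$ is at most $|I|^{-3}$ for all small $I$. This gives the first bound. The second is L\'evy's modulus of continuity.

(c) Extend $W$ to negative times. For $t'\in4^{-n}\mathbb Z$ let $\Sigma=\sum_{j=0}^n2^j\osc_{[t'-4^{-j},t']}W$. Splitting at the times $t'-4^{-j}$ bounds $\Sigma$ by a sum of $n+1$ independent variables with uniformly bounded exponential moments. So $\mathbb P(\Sigma>An)\le(Ce^{-A})^n$. For large $A$, almost surely $\Sigma\le An$ for all large $n$ and all such $t'\in[0,t_1+1]$. Given $t$, take $t'\in[t,t+4^{-n}]$. Some $j\in[n/2,n-1]$ has $2^j\osc_{[t'-4^{-j},t']}W\le3A$, and this interval contains $[t-4^{-j}/2,t]$. \qed

\subsection{Proof of Lemma~\ref{lem:smooth}}

The constant $c$ in $\omega$ will be decreased finitely many times. Let $s_e$ be the largest $s\le s_0$ such that $\osc_{[t_*-s',t_*]}f\le\psi(s')/4$ for all $s'\le s$. Lemma~\ref{lem:env}(b), summed over dyadic lags, gives $\Pi(s_e<s)\le C\omega(s)$. Hence
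\begin{equation}\label{eq:se}
\int s_e^{-j/2}\,d\Pi\le C^{j+1}\mu_j,\qquad\text{where }\mu_j=\sup_{s\le s_0}s^{-(j+1)/2}\omega(s).
\end{equation}

Let $r<t_*$ and $r\le t\le t_*$. Take a path with $t_*-s_e\le\tau<r$, and put $s=t_*-\tau$. Since $x\ge(x_*+\Lambda_{r-})/2$, we have $x-Z_\tau\ge(x_*-\Lambda_\tau)/2\ge\psi(s)/2$. So $x-Z_\tau-f_{\tau,t}\ge\psi(s)/4$, while $V_{\tau,t}\le C_0^2s$. As $\psi$ is increasing, \eqref{eq:gauss} gives
\begin{equation}\label{eq:Gj}
|\partial^jG(t,x)|\le C^{j+1}j^{j/2}\sup_{s'\le s}\,(s')^{-(j+1)/2}\omega(s').
\end{equation}

If $t_*-s_e<r$, use \eqref{eq:rep} to write $p^e_{r-}$ as $p^e_{t_*-s_e}$ minus an average of such kernels. Otherwise apply \eqref{eq:der} directly. Provided that $t=t_*$ or $s_e\ge2(t_*-r)$, we obtain
\[
|\partial^jp^e_{r-}(t,x)|\le C^{j+1}j^{j/2}\big(s_e^{-j/2}+\mu_j\big).
\]
This gives (c), with $J_e=C/s_e$. With \eqref{eq:se} it gives (a) for $r<t_*$. Letting $r\uparrow t_*$ gives (a) for $r=t_*$, with convergence of all derivatives.

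For (b), put $\bar s=t_*-r$. On $\{s_e\ge\bar s\}$ use \eqref{eq:Gj} for the paths with $r\le\tau<t_*$. On $\{s_e<\bar s\}$ use the last display, and sum over the dyadic values of $s_e$. Only lags $s\le\bar s$ occur in either case, and for these $\omega(s)\le\omega(s)^{1/2}\omega(\bar s)^{1/2}$. Halving $c$ gives (b). \qed

\subsection{Proof of Lemma~\ref{lem:pause}}

It suffices to treat fixed $n,P,C_1$ and a fixed rational $c_1\le1$. Only $z\in(0,\alpha]$ can occur. Conditions (ii) and (iii) persist when $\theta$ is decreased or $\delta$ is increased. So we may take $\theta$ dyadic and $\delta=4\sqrt\theta\,(y\theta^{c_1})^{1/n}$.

Define the stopping times
\[
S'_1=\inf\{t\ge H(z):\ell_t\le\delta\},\qquad S'_{i+1}=\inf\{t\ge S'_i+\theta:\ell_t\le\delta\}.
\]
If (ii) and (iii) hold, then $S'_i\le S_i$ and $\ell_{S'_i}\le\delta$ for $i\le n$. Hence for each $i\le n$,
\[
W_{S'_i,S'_i+s}\ge-2C_1\delta-C_1s^{1/2+\eta}\qquad\text{for all }s<\theta .
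\]
The function $s^{1/2+\eta}$ belongs to the Cameron--Martin space of $[0,1]$. By the Cameron--Martin formula, H\"older's inequality and the reflection principle, each of these events has conditional probability at most $C_\eps(\delta/\sqrt\theta)^{1-\eps}$ given $\cF^0_{S'_i}$, for any $\eps\in(0,1)$. So all $n$ of them occur with probability at most $C(y\theta^{c_1})^{1-\eps}$. Since $y\ge\theta$, this is at most $Cy\,\theta^{c_1/2}$ for small $\eps$.

There are at most $\alpha P/y$ values of $z$, and $\sum_y\sum_{\theta\le y}\theta^{c_1/2}<\infty$, the sums being over dyadic numbers in $(0,1]$. The Borel--Cantelli lemma completes the proof. \qed

\end{document}
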